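# The values $L(E,n)$ for all $n\ge 2$ and multiple Eisenstein–Kronecker series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goncharov and Levin expressed $L(E,2)$, for an elliptic curve $E/\mathbb Q$, through the elliptic dilogarithm of a rational divisor. Analogous formulas are known for $L(E,3)$ and $L(E,4)$. We prove such a formula for every integer $n\ge2$, with one explicit, absolutely convergent series in each weight. The main step is to show that Beilinson's regulator of any element of $K_{2n-2}$ of a curve over a number field is a matrix Massey product of rational functions. No conjecture on $K$-theory is assumed.

## 1. Introduction

### 1.1. Known results

Let $E/\mathbb Q$ be an elliptic curve. It is modular [BCDT], so by Beilinson [B2] each value $L(E,n)$, $n\geq 2$, is an elementary multiple of the regulator of an element of $K_{2n-2}(E)$. The problem is to express this regulator by values of an explicit function at algebraic points.

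* For $n=2$, Goncharov and Levin [GL, Theorem 1.1], building on Bloch [Bl], proved Zagier's conjecture: $L(E,2)\sim_{\mathbb Q^\times}\pi\mathcal L_{2,q}(P)$ for a rational divisor $P$ satisfying explicit conditions. Here $\mathcal L_{2,q}$ is the elliptic dilogarithm.
* For $n=3$, Goncharov [G1] proved a formula with double Eisenstein–Kronecker series, conjectured by Deninger [De].
* The case $n=4$ follows from the work of Goncharov and Rudenko [GR].
* Brunault [Br1, Br2] extended the cases $n=2,3$ to certain curves over number fields.

For general $n$, de Jeu [dJ] computed the regulator on a subgroup of $K_{2n-2}$, assuming the Beilinson–Soulé conjecture. Kupers, Rudenko and Sierra [KRS] recently expressed the values $\zeta_k(n)$ of Dedekind zeta functions by multiple polylogarithms for all $n$. Their proof uses the rank conjecture for number fields, which is not known for $\mathbb Q(E)$. To my knowledge, no formula of this kind for $L(E,n)$ was known for any $n\ge5$ when $E$ has no complex multiplication.

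### 1.2. New results

Let $\Lambda\subset\mathbb C$ be a lattice of covolume $v$. The characters of $\mathbb C/\Lambda$ are $\chi_\gamma(z)=\exp\big(\pi(z\bar\gamma-\bar z\gamma)/v\big)$, $\gamma\in\Lambda$. For $n\ge 2$ put

$$
\mathcal K_n(x_1,\dots,x_n)=\sum_{\gamma_1+\dots+\gamma_n=0}
\frac{\chi_{\gamma_1}(x_1)\cdots\chi_{\gamma_n}(x_n)}
{\bar\gamma_1\cdots\bar\gamma_n\cdot\gamma_1(\gamma_1+\gamma_2)\cdots(\gamma_1+\dots+\gamma_{n-1})},
\tag{1}
$$

omitting the terms with zero denominator. The series converges absolutely (Lemma 6.1). We extend it linearly to zero-cycles on $(\mathbb C/\Lambda)^n$. For $n=2$ and $\Lambda=\mathbb Z+\mathbb Z\tau$, Bloch's formula [GL, §3.3] says that the real part of $v^2\mathcal K_2(x_1,x_2)$ is $\pm\pi\mathcal L_{2,q}(x_1-x_2)$.

Let $X$ be a smooth projective geometrically connected curve over a number field $k$. Put $F=k(X)$ and $X(\mathbb C)=\coprod_{\sigma:k\to\mathbb C}X^\sigma(\mathbb C)$.

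A **chain of length $n$** is a sequence $A=(A_1,\dots,A_n)$, where $A_j$ is a $d_{j-1}\times d_j$ matrix with entries in $F^\times\otimes\mathbb Q$ and $d_0=d_n=1$. It defines a $k$-rational zero-cycle with rational coefficients on $X^n$:

$$
P(A)=\sum_{i_1,\dots,i_{n-1}}\operatorname{div}(A_1)_{1i_1}\times\operatorname{div}(A_2)_{i_1i_2}\times\dots\times\operatorname{div}(A_n)_{i_{n-1}1}.
$$

Write $a_j=d\log A_j$. For a dense open $U\subset X$, call a smooth function on $U(\mathbb C)$ *logarithmic* if near each puncture it is a polynomial in $\log|z|$ with smooth coefficients. The chain is **admissible** if the following three conditions hold.

**(S) Steinberg condition.** If $n\ge3$, the matrix products $\{A_j,A_{j+1}\}$, with entries in $K_2(F)\otimes\mathbb Q$, vanish.

**(V) Single-valuedness.** For some $U$ there are $d_i\times d_j$ matrices $g_{ij}$ of logarithmic functions, for $0\le i\le j\le n$ and $(i,j)\ne(0,n)$, with $g_{jj}=1$, $g_{j-1,j}=\log|A_j|^2$ and

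$$dg_{ij}=\bar a_{i+1}\,g_{i+1,j}+g_{i,j-1}\,a_j\qquad(i<j).$$

**(R) Residue condition.** For such a choice of the $g_{ij}$, the closed form $\eta_A=\bar a_1g_{1n}+g_{0,n-1}a_n$ has integral zero around every puncture.

**Theorem 1.** *Let $E$ be an elliptic curve over $\mathbb Q$. Write $E(\mathbb C)=\mathbb C/(\mathbb Z+\mathbb Z\tau)$ with $\operatorname{Im}\tau>0$ and $E(\mathbb R)^0=\mathbb R/\mathbb Z$. For every integer $n\ge2$ there is an admissible chain $A$ of length $n$ over $\mathbb Q(E)$ such that*

$$\boxed{\,L(E,n)=(\operatorname{Im}\tau)^{2\lfloor n/2\rfloor}\;\mathcal K_n\big(P(A)\big).\,}$$

This follows from a description of the whole of Beilinson's regulator

$$\operatorname{reg}:K_{2n-2}(X)_{\mathbb Q}\to H^2_{\mathcal D}(X(\mathbb C),\mathbb R(n))=H^1(X(\mathbb C),\mathbb R(n-1)).$$

**Theorem 2.** *Let $X$ be any curve as above, $n\ge2$, and $\xi\in K_{2n-2}(X)_{\mathbb Q}$.*

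*(a) There is an admissible chain $A$ of length $n$ over $F$ such that $\eta_A$ represents $\operatorname{reg}(\xi)|_{U(\mathbb C)}$.*

*(b) Suppose $X$ is an elliptic curve. On every component $X^\sigma(\mathbb C)=\mathbb C/\Lambda$, the coefficient of $d\bar z$ in the harmonic form representing $\operatorname{reg}(\xi)$ is*

$$-(v/\pi)^{n-1}\,\mathcal K_n\big(P(A)^\sigma\big).$$

For $n=2$ one recovers the formula of [GL] with the same divisor (Remark 5.1). Thus Theorems 1 and 2 extend the formulas of [GL, Theorems 1.1 and 1.2(i)] to all weights.

Two further statements are not proved here. The first is Goncharov's conjecture [G1, Conjecture 1.2], which asks for a more special series attached to the classical polylogarithms. Theorem 1 is related to it as the theorem of [KRS] is related to Zagier's conjecture on $\zeta_k(n)$. The second is a converse to Theorem 2, which would characterize the chains that come from $K$-theory.

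### 1.3. Method

We use an algebra $M$ that records the Massey products of degree one classes in Deligne cohomology. We show that $M$ satisfies a projective bundle formula, by covering projective space with complements of fibre-type hyperplane arrangements. Grothendieck's construction then lifts all Chern classes to $M$, for bundles of any rank. This is why the rank conjecture is not needed.

The idea of using Massey products for $L(E,n)$ is Deninger's [De]. The algebra $M$ is a Sullivan $1$-minimal model, as in Bloch–Kříž [BK]. Fibre-type arrangements are due to Falk and Randell [FR], and the use of rational $K(\pi,1)$ spaces to construct regulator cocycles goes back to Hain and MacPherson [HM]. The series (1) is a relative of the series that Goncharov attaches to trees [G2, §8].

## 2. Three differential graded algebras

In §§2–4, $F$ is any finitely generated field of characteristic zero. Varieties are smooth and quasi-projective over $\mathbb Q$ or over $F$. Our algebras $R$ are graded by a degree $j$ and a weight $k$, with components $R^j(k)$. The differential preserves the weight, and signs depend only on the degree. We write $HR$ for the cohomology and $R_+$ for the part of positive weight.

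### 2.1. The Deligne algebra $D$

For $Y$ over $\mathbb Q$, let $\mathcal A(Y)$ be Burgos's algebra of smooth complex forms on $Y(\mathbb C)$ with logarithmic singularities at infinity [Bu]. Locally on some normal crossings compactification, these are generated by smooth forms and by $\log|z_i|$, $dz_i/z_i$, $d\bar z_i/\bar z_i$. The algebra is functorial and stable under conjugation. With its Hodge filtration $\mathrm{Fil}$, it computes $H^*(Y(\mathbb C),\mathbb C)$ and its Hodge filtration. For $Y$ over $F$, spread $Y$ out and take the direct limit over the dense opens of a $\mathbb Q$-variety with function field $F$.

For $k\in\mathbb Z$ put

$$
D(Y)(k)=\big\{\omega\in\mathcal A(Y)\otimes_{\mathbb C}\mathbb C[t,dt]\ :\ \omega|_{t=0}\in\mathrm{Fil}^k,\ \ \omega|_{t=1}\in\overline{\mathrm{Fil}^k}\big\}.
$$

The sum $D(Y)$ over all $k$ is a graded commutative dg algebra. It computes real Deligne–Beilinson cohomology tensored with $\mathbb C$, together with its product.

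To see this, take the real form of $D(k)$ fixed by $\omega(t)\mapsto(-1)^k\overline{\omega(1-t)}$, and restrict it to $0\le t\le\frac12$. It maps multiplicatively to the usual path model of the Deligne complex (cf. [BT, §2.2]), which consists of forms lying in $\mathrm{Fil}^k$ at one end and in $(2\pi i)^k\mathcal A_{\mathbb R}$ at the other. Both complexes surject onto $\mathrm{Fil}^k$. Integration over $[0,\frac12]$ is a quasi-isomorphism from either kernel to $(\mathcal A/(2\pi i)^k\mathcal A_{\mathbb R})[-1]$. So the map is a quasi-isomorphism.

A unit $f$ defines a cocycle

$$u_f=(1-t)\,d\log f-t\,d\log\bar f-\log|f|^2\,dt\ \in D^1(Y)(1).\tag{2}$$

We use the following standard facts [B1, Gi, RSS].

**(D1)** The regulator is a natural ring homomorphism

$$r:\bigoplus_kH^k_{\mathcal M}(Y,\mathbb Q(k))\to\bigoplus_kH^kD(Y)(k).$$

We fix signs so that $r(f)=[u_f]$ on $H^1_{\mathcal M}(Y,\mathbb Q(1))=\mathcal O(Y)^\times_{\mathbb Q}$. Up to sign, the first Chern class is induced by $f\mapsto u_f$.

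**(D2)** Motivic and Deligne–Beilinson cohomology are homotopy invariant and have Gysin sequences compatible with products.

**(D3)** On the projective bundle of the universal bundle over the simplicial scheme $B_\bullet\mathrm{GL}_m$, the universal Chern classes satisfy

$$\sum_{i=0}^m c_i\cdot c_1(\mathcal O(1))^{m-i}=0,\qquad c_0=1.$$

They pull back to classes $c_i\in H^{2i}(\mathrm{GL}_m(F),D(F)(i))$, where the discrete group acts trivially on the coefficients. For $\xi\in K_q(F)_{\mathbb Q}$ with $q\ge1$, the class $c_n(\xi)\in H^{2n-q}D(F)(n)$ is obtained by pairing $c_n$ with a class in $H_q(\mathrm{GL}_m(F),\mathbb Q)$, for large $m$, that represents the Hurewicz image of $\xi$. Beilinson's regulator in weight $n$ is a nonzero rational multiple of $c_n$.

### 2.2. A connected algebra $N$

Let $k\ge1$. Define $D'(k)\subset D(k)$ as follows. It is zero in degree $0$ and equal to $D(k)$ in degrees $\ge2$. In degree $1$ it consists of the forms $\alpha(t)+u\,dt$ with $u$ independent of $t$.

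The space $D^0(k)$ consists of the polynomials in $t$ that vanish at $0$ and $1$. Hence $d$ is injective on it, and $D^1(k)=D'^1(k)\oplus dD^0(k)$. So $D'(k)\to D(k)$ is a quasi-isomorphism.

For connected $Y$, put $N(Y)(0)=\mathbb Q$ in degree $0$. For $k\geq1$ put

$$
N^j(Y)(k)=\begin{cases}
D'^j(Y)(k),&j<k,\\
\{(z,s)\in D'^k(Y)(k)\times H^k_{\mathcal M}(Y,\mathbb Q(k)):\ dz=0,\ [z]=r(s)\},&j=k,\\
0,&j>k.
\end{cases}
$$

The differential into degree $k$ is $x\mapsto(dx,0)$. Two pairs multiply componentwise, and all other products are products of the underlying forms.

This defines a functorial graded commutative dg algebra over $\mathbb Q$, with a natural map $N\to D$. Its cohomology is

$$
H^jN(Y)(k)=\begin{cases}H^jD(Y)(k),&j<k,\\ H^k_{\mathcal M}(Y,\mathbb Q(k)),&j=k,\\0,&j>k.\end{cases}\tag{3}
$$

In weight one, $N(Y)(1)$ is $\mathcal O(Y)^\times_{\mathbb Q}$ in degree one, and it maps to $D$ by $f\mapsto u_f$.

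### 2.3. The $1$-minimal model $M$

We define an exterior algebra over $\mathbb Q$,

$$M(Y)=\textstyle\bigwedge\mathcal L(Y),\qquad\mathcal L=\bigoplus_{k\ge1}\mathcal L_k,$$

with $\mathcal L_k$ in degree $1$ and weight $k$, together with a map of dg algebras $\varphi:M(Y)\to N(Y)$. Suppose that $\bigwedge\mathcal L_{<k}$, its differential and $\varphi$ have been constructed. Put

$$
\mathcal L_k=\big\{(c,x)\in({\textstyle\bigwedge^2}\mathcal L_{<k})(k)\times N^1(k)\ :\ dc=0,\ \varphi(c)=dx\big\},
$$

with $d(c,x)=c$ and $\varphi(c,x)=x$.

The construction is functorial in $Y$, and $\mathcal L_1=\mathcal O(Y)^\times_{\mathbb Q}$. Since $N^0(k)=0$ for $k\ge1$, the definition gives at once:

$$
\varphi\text{ is bijective on }H^0\text{ and }H^1,\text{ and injective on }H^2.\tag{4}
$$

## 3. Removing sections from an affine line

Let $Y$ be a connected affine variety over $F$. Let $b_0,\dots,b_l\in\mathcal O(Y)$, $l\ge0$, be functions whose pairwise differences are units. Put

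$$Y'=\{(y,x)\in Y\times\mathbb A^1:\ x\ne b_i(y)\text{ for }1\le i\le l\}.$$

We call $Y'\to Y$ an *elementary step*. It has the section $s$ given by $x=b_0$. The units

$$e_i=\frac{x-b_i}{b_0-b_i},\qquad 1\le i\le l,$$

define cocycles of degree one and weight one, with $s^*e_i=0$.

**Proposition 3.1.** *For each of $R=D,N,M$, the $HR(Y)$-module $HR(Y')$ is free with basis $1,e_1,\dots,e_l$.*

*Proof.* The removed sections are disjoint, and $e_i$ has order $\delta_{ij}$ along the $j$-th one. So multiplication by the $e_i$ splits the Gysin sequence of $Y'\subset Y\times\mathbb A^1$. By (D2), this proves the statement for $D$ and for motivic cohomology. The case of $N$ follows from (3), since multiplication by $e_i$ preserves $j-k$.

For the remaining case write $M=M(Y)$ and $M'=M(Y')$, and similarly $N,N'$. Let $W$ be the span of the $e_i$. The section gives

$$\mathcal L(Y')=\mathcal L(Y)\oplus\mathcal J,\qquad\mathcal J=\ker s^*,\qquad \mathcal J_1=W.$$

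Hence $C=M\otimes(\mathbb Q\oplus W)$ is a dg submodule of $M'$. We must show that $M'/C$ is acyclic.

*Step 1: $H^1(M'/C)=H^2(M'/C)=0$.* The composite

$$H^jC=H^jM\oplus (H^{j-1}M\otimes W)\to H^jM'\to H^jN'=H^jN\oplus (H^{j-1}N\otimes W)$$

is $\varphi\oplus\varphi$. By (4), $H^1C\to H^1M'$ is bijective and $H^2C\to H^2M'$ is injective.

Let $y\in H^2M'$. Then $\varphi(y)=\varphi(s^*y)+\sum\varphi(y_i)e_i$ for some $y_i\in H^1M$. By (4), $y=s^*y+\sum y_ie_i$. So $H^2C\to H^2M'$ is bijective.

Suppose $y_0+\sum y_ie_i\in H^3C$ maps to zero in $H^3M'$. Applying $s^*$ gives $y_0=0$. Applying $\varphi$ gives $\varphi(y_i)=0$, and so $y_i=0$ by (4). Thus $H^3C\to H^3M'$ is injective. The long exact sequence now gives the claim.

*Step 2.* Put $\Phi=M'/M_+M'=\bigwedge\mathcal J$. Then $\Phi(0)=\mathbb Q$ and $\Phi(1)=W$. Filter $M'/C$ by the weight of the factor in $M$. This gives a finite filtration of $(M'/C)(k)$ whose graded pieces are the tensor product complexes

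$$M(k-i)\otimes\Phi(i),\qquad 2\le i\le k.\tag{5}$$

We prove by induction on $k\ge2$ that $\Phi(k)$ is acyclic. By the inductive hypothesis and (5), $H\Phi(k)=H(M'/C)(k)$. So Step 1 gives $H^1\Phi(i)=H^2\Phi(i)=0$ for $2\le i\le k$.

This says that $d$ maps $\mathcal J_i$ isomorphically onto the space of $2$-cocycles of weight $i$ in $\bigwedge\mathcal J_{<i}$. That property determines $\Phi$ in weights $\le k$ from $W$, up to isomorphism. The Chevalley–Eilenberg algebra of the free Lie algebra on $W^\vee$ has cohomology $\mathbb Q\oplus W$, so it has the same property. It is therefore isomorphic to $\Phi$ in weights $\le k$, and $\Phi(k)$ is acyclic.

By (5), $M'/C$ is acyclic. ∎

## 4. Lifting the Chern classes

Fix $m\ge2$. Call an open subset $Y\subset\mathbb P^{m-1}_F$ **good** if, in suitable affine coordinates on the complement of some $F$-hyperplane, it is obtained from $\operatorname{Spec}F$ by $m-1$ elementary steps in which all the $b_i$ are affine-linear functions of the preceding coordinates.

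A good open is the complement of finitely many $F$-hyperplanes. The good opens form a poset $\mathcal B$ under inclusion, on which $G=\mathrm{GL}_m(F)$ acts.

Fix an embedding $\iota:F\to\mathbb C$, and write $Y_\iota\subset\mathbb P^{m-1}(\mathbb C)$ for the resulting set of complex points. The embedding is used only to compute the cohomology of $\mathcal B$.

**Lemma 4.1.** *For each $p\in\mathbb P^{m-1}(\mathbb C)$, the poset $\{Y\in\mathcal B:p\in Y_\iota\}$ is nonempty and directed downwards.*

*Proof.* Choose an $F$-hyperplane missing $p$ as the hyperplane at infinity. It suffices to prove the following by induction on $d$. Given $p\in\mathbb C^d$ and distinct affine $F$-hyperplanes $\ell_i=0$, $1\le i\le l$, that miss $p$, some good open of $\mathbb A^d_F$ contains $p$ and avoids them all. The case $d=0$ is trivial.

Choose one further $F$-hyperplane $\ell_0=0$ missing $p$. Let $\ell'_i$ be the linear part of $\ell_i$. The complex linear forms $\ell_i'/\ell_i(p)$ are nonzero. They are also pairwise distinct, because the affine functions $\ell_i/\ell_i(p)$ are distinct and agree at $p$. Since $F^d$ is Zariski dense in $\mathbb C^d$, there is $w\in F^d$ on which these forms take distinct nonzero values.

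Choose coordinates $(y,x)$ with $w=\partial/\partial x$. Then $\ell_i=\ell_i'(w)\,(x-b_i(y))$, and the numbers $b_i(y(p))$ are distinct. By induction there is a good open containing $y(p)$ on which all $b_i-b_j$, $i\neq j$, are units. The corresponding elementary step is the required open. ∎

Let $Y$ be good, with a chosen tower of elementary steps. A *monomial* is a product of classes $e_i$, at most one from each step. By Proposition 3.1, the monomials form a basis of $HR(Y)$ over $HR(F)$ for $R=M$ and $R=D$. Define a functor

$$B(Y)=HM(Y)\big/HM(F)_+\cdot HM(Y)=\bigoplus_{j=0}^{m-1}B^j(Y).$$

Here $B^j(Y)$ has degree $j$ and weight $j$. It is finite dimensional, with basis the monomials of length $j$.

Let $\mathcal C$ be the category whose objects are the good opens and whose morphisms $Y\to Y'$ are the elements $\sigma\in G$ with $\sigma Y\subset Y'$. For a contravariant functor $R$ from $\mathcal C$ to dg algebras, let $C^*(\mathcal C,R)$ be the total complex of

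$$p\longmapsto\prod_{Y_0\to\dots\to Y_p}R(Y_0),$$

with the Alexander–Whitney product. Write $H(\mathcal C,R)$ for its cohomology. We use the same notation for $\mathcal B$. The functor $\mathcal C\to G$ gives an algebra map $C^*(G,R(F))\to C^*(\mathcal C,R)$ for $R=M,D$.

For each good $Y$, choose a linear form $\ell_Y$ without zeros on $Y$. The units

$$h(\sigma:Y\to Y')=\sigma^*\ell_{Y'}/\ell_Y\in\mathcal L_1(Y)$$

form a cocycle $h\in C^*(\mathcal C,M)$ of total degree $2$ and weight $1$.

**Lemma 4.2.** *For every $\mathbb Q$-vector space $T$ and $0\le j<m$, multiplication by $h^j$ is an isomorphism*

$$H^{p-j}(G,T)\xrightarrow{\ \sim\ } H^p(\mathcal C,T\otimes B^j).$$

*Proof.* We first work over $\mathcal B$. The group $H^jM(Y)(j)$ is the quotient of $\bigwedge^j\mathcal O(Y)^\times_{\mathbb Q}$ by the multiples of $d\mathcal L_2$. By (3), the elements of $d\mathcal L_2$ vanish in $H^2_{\mathcal M}(Y,\mathbb Q(2))$, and hence in $K_2(F(Y))_{\mathbb Q}$. So they are killed by $d\log\wedge\, d\log$.

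The operator $d\log$ on $Y_\iota$ also kills $F^\times$. It therefore defines a natural map of dg algebras from $B(Y)\otimes\mathbb C$, with zero differential, to the de Rham complex of $Y_\iota$. This map is a quasi-isomorphism, since the Gysin argument of Proposition 3.1 shows that the monomials also form a basis of $H^*(Y_\iota,\mathbb C)$.

We now use the Seifert–van Kampen theorem in the form [Lu, Theorem A.3.1]: a space is weakly equivalent to the homotopy colimit of a poset of open subsets if, for each point, the members containing that point form a weakly contractible poset. By Lemma 4.1 this applies to the sets $Y_\iota$. We obtain a ring isomorphism

$$H(\mathcal B,B\otimes\mathbb C)\cong H^*(\mathbb P^{m-1}(\mathbb C),\mathbb C).$$

It takes $h$ to $\pm2\pi i\,c_1(\mathcal O(1))$, because $h$ is a transition cocycle of $\mathcal O(1)$. So $1,h,\dots,h^{m-1}$ is a basis. The left side is the direct sum of the groups $H^p(\mathcal B,B^j\otimes\mathbb C)$, and $h^j$ lies in the summand with $p=j$. Hence, for $T=\mathbb C$,

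$$H^j(\mathcal B,T\otimes B^j)=T\cdot h^j\cong T,\qquad H^p(\mathcal B,T\otimes B^j)=0\quad(p\ne j).\tag{6}$$

Since each $B^j(Y)$ is finite dimensional, $C^*(\mathcal B,T\otimes B^j)=\operatorname{Hom}_{\mathbb Q}(C_*,T)$ for a complex $C_*$ that does not depend on $T$. So (6) holds for every $T$.

Finally, $\mathcal C$ is the semidirect product of $\mathcal B$ and $G$. There is thus a Hochschild–Serre spectral sequence

$$H^a(G,H^b(\mathcal B,T\otimes B^j))\Rightarrow H^{a+b}(\mathcal C,T\otimes B^j).$$

By (6) it has a single nonzero row. The class $h^j$ is defined on $\mathcal C$, so $G$ acts trivially on that row, and multiplication by $h^j$ gives the stated isomorphism. ∎

**Proposition 4.3 (projective bundle formula).** *For $R=M$ and $R=D$, the module $H(\mathcal C,R)$ is free over $H(G,R(F))$ with basis $1,h,\dots,h^{m-1}$.*

*Proof.* Let $S_j(Y)\subset HR(Y)$ be the $HR(F)$-submodule generated by the image of the part of $HM(Y)$ of weight $\le j$. This is a subfunctor on $\mathcal C$. It is free on the monomials of length $\le j$, so $S_{m-1}=HR$.

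The weight $j$ part of $HM(F)_+\cdot HM(Y)$ maps into $S_{j-1}(Y)$. Multiplication therefore induces a natural map

$$HR(F)\otimes B^j\to S_j/S_{j-1}.$$

The monomial bases show that it is an isomorphism.

Consider the map of complexes

$$\bigoplus_{j=0}^{m-1}C^*(G,R(F))\cdot h^j\longrightarrow C^*(\mathcal C,R).\tag{7}$$

Filter both sides by cochain degree, where $h^j$ has cochain degree $j$. We obtain a map of first quadrant spectral sequences. On the $E_1$ page it is

$$\bigoplus_jC^*(G,HR(F))\cdot h^j\to C^*(\mathcal C,HR).$$

This map sends the summands with index $\le j$ into $C^*(\mathcal C,S_j)$. By Lemma 4.2 it is a quasi-isomorphism on the graded pieces of this finite filtration. So (7) is an isomorphism on the $E_2$ page, and hence a quasi-isomorphism. ∎

**Theorem 3.** *For all $q,n\ge1$ and $\xi\in K_q(F)_{\mathbb Q}$, the class $c_n(\xi)$ lies in the image of*

$$H^{2n-q}M(F)(n)\to H^{2n-q}D(F)(n).$$

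*Proof.* Take $m\ge \max(n,2)$ large enough for (D3). The projective bundle in (D3) is the nerve of the action of $\mathrm{GL}_m$ on $\mathbb P^{m-1}_{\mathbb Q}$. A string $Y_0\xrightarrow{\sigma_1}\cdots\xrightarrow{\sigma_p}Y_p$ in $\mathcal C$ gives a morphism

$$Y_0\to\mathbb P^{m-1}\times\mathrm{GL}_m^p,\qquad y\mapsto(y,\sigma_1,\dots,\sigma_p).$$

These morphisms form a simplicial map. The pullback of $\mathcal O(1)$ is trivialized in simplicial degree zero by the $\ell_Y$, with transition cocycle $h$. So $c_1(\mathcal O(1))$ pulls back to $h'=\pm h$, and (D3) gives

$$\sum_{i=0}^m c_i\,h'^{\,m-i}=0\quad\text{in }H(\mathcal C,D).$$

By Proposition 4.3 for $M$, there are classes $\tilde c_i\in H^{2i}(G,M(F)(i))$, with $\tilde c_0=1$, such that

$$\sum_{i=0}^m\tilde c_i\,h'^{\,m-i}=0\quad\text{in }H(\mathcal C,M).$$

By Proposition 4.3 for $D$, the coefficients of such a relation are unique. Hence $\tilde c_i$ maps to $c_i$. Pairing $\tilde c_n$ with the homology class of $\xi$ gives the required lift. ∎

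## 5. Proof of Theorem 2(a)

Now let $F=k(X)$ and $n\ge2$. On a curve $\mathrm{Fil}^n=0$. So integration over $t\in[0,1]$ identifies $H^2D(F)(n)$ with $\varinjlim_UH^1(U(\mathbb C),\mathbb C)$. By §2.1 this is the usual identification, up to a factor $\pm2$.

By Theorem 3 there is a cocycle $c\in M^2(F)(n)$ whose image $z=z_0(t)+dt\wedge z_1(t)$ in $D^2(F)(n)$ has the following property:

$$\eta:=\int_0^1z_1(t)\,dt\quad\text{represents }\operatorname{reg}(\xi)\text{ on some }U(\mathbb C).\tag{8}$$

We shrink $U$ whenever necessary.

**Step 1: matrices.** The differential of an element of $\mathcal L_j$ involves only $\mathcal L_{<j}$. So there is a finite dimensional graded subspace $\mathcal L'\subset\mathcal L_{<n}(F)$ with $c\in\bigwedge^2\mathcal L'$ and $d\mathcal L'\subset\bigwedge^2\mathcal L'$.

Adjoin a formal generator $e$ of weight $n$ with $de=c$. Since $d^2=0$, the dual of $\mathcal L'\oplus\mathbb Qe$ is a Lie algebra $\mathfrak n$, which we grade by positive weights. The element $\varepsilon$ dual to $e$ is central. The canonical element $\theta\in\mathcal L'^\vee\otimes\mathcal L'\subset\mathfrak n\otimes M^1(F)$ satisfies

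$$d\theta+\tfrac12[\theta,\theta]=-\varepsilon\otimes c.$$

By the Poincaré–Birkhoff–Witt theorem, $\varepsilon$ is nonzero in the enveloping algebra of $\mathfrak n$. Divide that algebra by its part of weight $>n$, and by a hyperplane in weight $n$ that does not contain $\varepsilon$. The quotient is a graded right $\mathfrak n$-module $V=\bigoplus_{j=0}^nV_j$, with $V_0=\mathbb Q\cdot1$ and $V_n=\mathbb Q\cdot\varepsilon$.

Choose bases of the other $V_j$, write elements of $V$ as row vectors, and apply $\varphi$. Then $\theta$ becomes a strictly upper triangular block matrix whose block $\theta_{ij}$ has entries in $N^1(F)(j-i)$. It satisfies

$$d\theta+\theta\theta=-\varphi(c)\,J,\tag{9}$$

where $J$ has a single nonzero entry, equal to $1$, in the block $(0,n)$.

Put $A_j=\theta_{j-1,j}$. Its entries lie in $N^1(F)(1)=F^\times\otimes\mathbb Q$, so $A$ is a chain. If $n\ge3$, the block $(j-1,j+1)$ of (9) shows that $A_jA_{j+1}$ vanishes in $H^2N(F)(2)=K_2(F)_{\mathbb Q}$. This is condition (S).

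**Step 2: a gauge transformation.** Map (9) to $D(F)$ and write $\theta=\alpha(t)+u\,dt$. By the definition of $N$, the matrix $u$ does not depend on $t$.

Let $a$ be the block matrix with $a_1,\dots,a_n$ just above the diagonal and zeros elsewhere. Nonzero one-forms do not lie in $\mathrm{Fil}^2$ or its conjugate. Together with (2), this gives

$$\alpha(0)=a,\qquad\alpha(1)=-\bar a.$$

Put $g_t=\exp(-tu)$ and $\theta'=g_t^{-1}dg_t+g_t^{-1}\theta g_t$, where $d$ includes the $t$-derivative. Then $\theta'$ has no $dt$ component. Since $J$ commutes with $g_t$,

$$d\theta'+\theta'\theta'=-zJ.$$

The $dt$ component of this equation is $\partial_t\theta'=-z_1J$. Hence $\theta'(1)-\theta'(0)=-\eta J$.

Write $g=\exp(-u)$. Then $\theta'(0)=a$ and $\theta'(1)=g^{-1}dg-g^{-1}\bar ag$. Since $gJ=J$, we obtain

$$dg=\bar a\,g+g\,a-\eta J.\tag{10}$$

The entries of $g$ are logarithmic functions, and $g_{j-1,j}=\log|A_j|^2$ by (2). The blocks of (10) other than $(0,n)$ give condition (V). The block $(0,n)$ says that $\eta_A=\eta+dg_{0n}$.

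By (8), $\eta_A$ represents the restriction of $\operatorname{reg}(\xi)$. This class comes from $X(\mathbb C)$, so its integrals around the punctures vanish. This is condition (R). ∎

**Remark 5.1.** For $n=2$, Matsumoto's theorem and (D1) allow us to take for $c\in\bigwedge^2F^\times_{\mathbb Q}$ a rational multiple of a presentation $\sum\{f_i,f'_i\}$ of $\xi$. The image of $P(A)$ under $(x_1,x_2)\mapsto x_1-x_2$ is then, modulo even divisors, a multiple of the divisor $\sum(f_i)*(f_i')^-$ of [GL]. One may take exactly this multiple, using the row $(f_i)$ and the column $(f'_i)$ as the chain.

## 6. Fourier expansion and proof of Theorem 2(b)

**Lemma 6.1.** *For $\lambda\in\Lambda$,*

$$\sum_{\mu\ne0,\lambda}|\mu|^{-3/2}\,|\lambda-\mu|^{-1}\ll(1+|\lambda|)^{-1/2}.\tag{11}$$

*The series (1) converges absolutely and uniformly.*

*Proof.* For $\lambda=0$ the sum in (11) converges. For $\lambda\ne0$, split it into three ranges.

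* The range $|\mu|\le|\lambda|/2$ contributes $\ll|\lambda|^{-1}\cdot|\lambda|^{1/2}$.
* The range $|\lambda|/2<|\mu|\le2|\lambda|$ contributes $\ll|\lambda|^{-3/2}\cdot|\lambda|$.
* The range $|\mu|>2|\lambda|$ contributes $\ll\sum_{|\mu|>2|\lambda|}|\mu|^{-5/2}\ll|\lambda|^{-1/2}$.

This proves (11).

For $\lambda\neq0$ define

$$\rho_1(\lambda)=|\lambda|^{-2},\qquad\rho_{j+1}(\lambda)=|\lambda|^{-1}\sum_{\mu\ne0,\lambda}\rho_j(\mu)\,|\lambda-\mu|^{-1}.$$

By (11) and induction, $\rho_j(\lambda)\ll_j|\lambda|^{-3/2}$. Use the partial sums $\gamma_1+\dots+\gamma_j$ as summation variables in (1). The sum of the absolute values of its terms is then $\sum_{\lambda\neq0}\rho_{n-1}(\lambda)|\lambda|^{-1}$, which is finite. ∎

On $\mathbb C/\Lambda$, write $\langle f\rangle$ for the mean of $f$ and $\hat f(\gamma)=\langle f\chi_{-\gamma}\rangle$. We have

$$\partial_z\chi_\gamma=\frac{\pi\bar\gamma}{v}\chi_\gamma,\qquad\partial_{\bar z}\chi_\gamma=-\frac{\pi\gamma}{v}\chi_\gamma.$$

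A logarithmic function lies in $L^p$ for every $p<\infty$, and its first derivatives are integrable. They are also its distributional derivatives, because the boundary terms on a circle of radius $\epsilon$ are $O(\epsilon|\log\epsilon|^b)$ for some $b$. In particular, these derivatives have mean zero.

**Proposition 6.2.** *Let $A$ be a chain of length $n$ on $\mathbb C/\Lambda$ satisfying (V). Write the $(0,1)$-part of $\eta_A$ as $\kappa\,d\bar z$. Then*

$$\langle\kappa\rangle=-(v/\pi)^{n-1}\mathcal K_n(P(A)).$$

*Proof.* We first remove the constants of integration in (V). Form the unipotent block matrix $g=(g_{ij})$, with $g_{0n}=0$. Write $\bar a=\psi\,d\bar z$ and $\bar a_j=\psi_j\,d\bar z$. Condition (V) gives

$$\partial_{\bar z}g=\psi g-\kappa J.$$

The matrix $w=g\langle g\rangle^{-1}$ satisfies the same equation, because $J\langle g\rangle^{-1}=J$. Its mean is the identity matrix. So the blocks $w_j=w_{jn}$ of its last column satisfy

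$$w_n=1,\qquad\partial_{\bar z}w_j=\psi_{j+1}w_{j+1},\qquad\langle w_j\rangle=0\qquad(1\le j<n).\tag{12}$$

Taking the mean of the block $(0,n)$ of the equation gives

$$\langle\kappa\rangle=\langle\psi_1w_1\rangle.\tag{13}$$

If $\operatorname{div}f=\sum n_x(x)$, then $\partial_z\partial_{\bar z}\log|f|^2=\pi\sum n_x\delta_x$. Let $\Delta_j(\gamma)$ be the matrix obtained by evaluating $\chi_{-\gamma}$ on the divisors of the entries of $A_j$. Since $\psi_j=\partial_{\bar z}\log|A_j|^2$, we get

$$\hat\psi_j(0)=0,\qquad\hat\psi_j(\gamma)=\Delta_j(\gamma)/\bar\gamma\quad(\gamma\ne0).$$

We claim that for $\lambda\ne0$ and $1\le j<n$,

$$\hat w_j(\lambda)=-\frac{v}{\pi\lambda}\sum_{\mu}\hat\psi_{j+1}(\lambda-\mu)\,\hat w_{j+1}(\mu),\qquad\hat w_j(\lambda)\ll|\lambda|^{-3/2}.\tag{14}$$

For $j=n-1$ this follows directly from (12). We proceed by descending induction. The entries of $\psi_{j+1}$ lie in $L^{3/2}$, and the Fejér means of $w_{j+1}$ converge to it in $L^3$. The sum in (14) converges absolutely by (11). By Hölder's inequality and dominated convergence, it therefore equals the Fourier coefficient of $\psi_{j+1}w_{j+1}$ at $\lambda$. Now (12) gives the formula in (14), and (11) gives the bound.

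The same argument shows that $\langle\psi_1w_1\rangle=\sum_\mu\hat\psi_1(-\mu)\hat w_1(\mu)$. Substituting (14) repeatedly into (13), we find

$$\langle\kappa\rangle=\Big(-\frac v\pi\Big)^{n-1}\sum_{\gamma_1+\dots+\gamma_n=0}\frac{\Delta_1(\gamma_1)\cdots\Delta_n(\gamma_n)}{\bar\gamma_1\cdots\bar\gamma_n\,\prod_{j=1}^{n-1}(\gamma_{j+1}+\dots+\gamma_n)}.$$

Terms with zero denominator do not occur, since $\hat\psi_j(0)=0$ and $\hat w_j(0)=0$ for $j<n$.

Use $\gamma_{j+1}+\dots+\gamma_n=-(\gamma_1+\dots+\gamma_j)$, which cancels the sign $(-1)^{n-1}$. Then replace every $\gamma_i$ by $-\gamma_i$. The denominator has degree $2n-1$, so it changes sign. The numerator becomes the value of $\chi_{\gamma_1}\times\dots\times\chi_{\gamma_n}$ on $P(A)$. This gives the stated formula. ∎

*Proof of Theorem 2(b).* Take the chain $A$ from part (a). The complex $\mathcal A(U)$ computes the cohomology of $U(\mathbb C)$. So $\eta_A$ differs from the harmonic representative of $\operatorname{reg}(\xi)$ by the differential of a logarithmic function. The coefficients of that differential have mean zero. Proposition 6.2 now gives the result. ∎

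## 7. Proof of Theorem 1

We use Beilinson's theorem on modular curves [B2], transported to $E$ by a modular parametrization [BCDT]; see also [Br2].

**Theorem (Beilinson).** *For every $n\ge2$ there is $\xi\in K_{2n-2}(E)_{\mathbb Q}$ such that*

$$\operatorname{reg}(\xi)=L'(E,2-n)\,(2\pi i)^{n-1}\beta,$$

*where $\beta\in H^1(E(\mathbb C),\mathbb Q)$ is nonzero and complex conjugation on $E(\mathbb C)$ acts on $\beta$ by $(-1)^{n-1}$.*

Write $\sim$ for equality up to a factor in $\mathbb Q^\times$. For $\Lambda=\mathbb Z+\mathbb Z\tau$ we have $v=\operatorname{Im}\tau$. In our uniformization, complex conjugation is $z\mapsto\bar z$, and $2\operatorname{Re}\tau\in\mathbb Z$. Hence

$$\beta\sim d\operatorname{Re}z\quad(n\text{ odd}),\qquad\beta\sim v^{-1}\,d\operatorname{Im}z\quad(n\text{ even}).$$

The coefficients of $d\bar z$ in these two forms are $1/2$ and $i/(2v)$.

Put $\delta=0$ for odd $n$ and $\delta=1$ for even $n$. Theorem 2 gives an admissible chain $A$ over $\mathbb Q(E)$ with

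$$(v/\pi)^{n-1}\,\mathcal K_n(P(A))\sim\pi^{n-1}v^{-\delta}L'(E,2-n).$$

Let $N_E$ be the conductor. The function $N_E^{s/2}(2\pi)^{-s}\Gamma(s)L(E,s)$ is invariant up to sign under $s\mapsto2-s$. Evaluating it at $s=n$ and $s=2-n$ gives

$$L(E,n)\sim\pi^{2n-2}L'(E,2-n).$$

Since $n-1+\delta=2\lfloor n/2\rfloor$, we conclude that

$$L(E,n)\sim v^{2\lfloor n/2\rfloor}\,\mathcal K_n(P(A)).$$

Multiplying $A_1$ and the $g_{0j}$, $j\geq1$, by a rational number preserves admissibility and multiplies $P(A)$ by that number. We can therefore make the relation an equality. ∎

## References

[B1] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985), 2036–2070.

[B2] A. Beilinson, *Higher regulators of modular curves*, Contemp. Math. 55 (1986), 1–34.

[Bl] S. Bloch, *Higher regulators, algebraic K-theory, and zeta functions of elliptic curves*, CRM Monograph Series 11, AMS, 2000.

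[BK] S. Bloch, I. Kříž, *Mixed Tate motives*, Ann. of Math. 140 (1994).

[BCDT] C. Breuil, B. Conrad, F. Diamond, R. Taylor, *On the modularity of elliptic curves over Q*, J. Amer. Math. Soc. 14 (2001).

[Br1] F. Brunault, *On Zagier's conjecture for base extensions of elliptic curves*, arXiv:1204.0374.

[Br2] F. Brunault, *Non-critical equivariant L-values of modular abelian varieties*, arXiv:1402.4495.

[BT] U. Bunke, G. Tamme, *Multiplicative differential algebraic K-theory and applications*, arXiv:1311.1421.

[Bu] J. I. Burgos, *A $C^\infty$ logarithmic Dolbeault complex*, Compositio Math. 92 (1994).

[De] C. Deninger, *Higher order operations in Deligne cohomology*, Invent. Math. 120 (1995).

[dJ] R. de Jeu, *Towards regulator formulae for curves over number fields*, arXiv:math/9811192.

[FR] M. Falk, R. Randell, *The lower central series of a fiber-type arrangement*, Invent. Math. 82 (1985).

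[Gi] H. Gillet, *Riemann–Roch theorems for higher algebraic K-theory*, Adv. Math. 40 (1981).

[G1] A. Goncharov, *Deninger's conjecture on L-functions of elliptic curves at s=3*, arXiv:alg-geom/9512016.

[G2] A. Goncharov, *Multiple zeta-values, Galois groups, and geometry of modular varieties*, arXiv:math/0005069.

[GL] A. Goncharov, A. Levin, *Zagier's conjecture on L(E,2)*, Invent. Math. 132 (1998); arXiv:alg-geom/9508008.

[GR] A. Goncharov, D. Rudenko, *Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$*, arXiv:1803.08585.

[HM] R. Hain, R. MacPherson, *Higher logarithms*, Illinois J. Math. 34 (1990).

[KRS] A. Kupers, D. Rudenko, I. Sierra, *Mixed Tate motives over number fields*, arXiv:2608.26392.

[Lu] J. Lurie, *Higher Algebra*, 2017.

[RSS] M. Rapoport, N. Schappacher, P. Schneider (eds.), *Beilinson's conjectures on special values of L-functions*, Academic Press, 1988; the chapters by Schneider, Esnault–Viehweg and Jannsen.
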